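\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\Z{\mathbf Z}
\newcommand\Q{\mathbf Q}
\newcommand\R{\mathbf R}
\newcommand\Cp{\mathbf C}
\newcommand\Fp{\mathbf F_p}
\newcommand\Pone{\mathbf P^1}
\newcommand\tr{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Quasi-isometric rigidity for elementary subgroups of $PSL_2$ over rings of dimension at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R$ be a finitely generated domain of Krull dimension at least two which is generated by its units, such as $\Z[t^{\pm1}]$ or $\Fp[s^{\pm1},t^{\pm1}]$, and let $E_R$ be the elementary subgroup of $PSL_2(R)$. We prove that a coarse embedding of $E_R$ into $PGL_2$ of an algebraically closed field is close to a homomorphism, unless its image stays near a Borel subgroup. Consequently every quasi-isometry of $E_R$ is close to a commensuration, every finitely generated group quasi-isometric to $E_R$ is virtually isomorphic to it, and the quasi-isometry type of $E_R$ determines the normalization of $R$.
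\end{abstract}

\section{Introduction}

Schwartz \cite{S2} discovered that every quasi-isometry of a nonuniform lattice in a rank one simple Lie group, not locally isomorphic to $SL_2(\R)$, is at bounded distance from a commensurator. The same was proved for irreducible nonuniform lattices of higher rank in \cite{FS,S1,E}. Taback \cite{T} obtained the first $S$-arithmetic case, the group $PSL_2(\Z[\frac1p])$. Wortman \cite{W1,W2} completed the $S$-arithmetic theory in characteristic zero and obtained partial results over global function fields. Fisher and Nguyen \cite{FN} extended the phenomenon to quasi-isometric embeddings between certain nonuniform lattices of equal higher rank.

The arithmetic groups in these theorems are defined over rings of Krull dimension one. The proofs rely on the fact that such a group is a lattice, and so fills a product of symmetric spaces and locally finite buildings away from a family of horoballs.

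This description is lost if the prime $p$ is replaced by an indeterminate $t$. The group $PSL_2(\Z[t^{\pm1}])$ acts on a product of two trees, but the trees have infinite valence. It contains a free abelian group of infinite rank, and it is not finitely presented \cite{KM,BW}. To our knowledge, no quasi-isometric rigidity theorem has been proved for $PSL_2$ or its elementary subgroup over a ring of dimension at least two.

We prove such a theorem in every dimension at least two and in every characteristic. The rigidity turns out to be stronger than in dimension one: it applies to coarse embeddings, and the target may be $PGL_2$ of any field.

\subsection{Statement of results}

We call an integral domain $R$ \emph{admissible} if it is generated as a ring by its units and contains a polynomial ring $\Z[t]$ or $\Fp[s,t]$. For finitely generated $R$, the second condition says that the Krull dimension is at least two, and the first can always be arranged by inverting one element.

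Let $E_R\subset PSL_2(R)$ be the subgroup generated by the elementary matrices. It is finitely generated whenever $R$ is finitely generated and generated by its units. It equals $PSL_2(R)$ if $R$ is a field or $\Z[\frac1p]$. Abramenko and Bux have announced that equality also holds for $R=\Z[t^{\pm1}]$; see \cite{A}, which also describes many rings for which it fails. We do not use their result.

All groups are regarded as discrete. Coarse embeddings and closeness are defined in \S\ref{sec:coarse}.

\medskip\noindent
{\bf Theorem A (Main Theorem).}
{\it Let $R$ be a finitely generated admissible domain, let $L$ be an algebraically closed field, and let $f:E_R\to PGL_2(L)$ be a coarse embedding. Then one of the following holds.
\begin{enumerate}
\item The image of $f$ lies in finitely many right cosets of a Borel subgroup.
\item The map $f$ is close to an injective homomorphism, whose image is conjugate to $E_{\iota(R)}$ for a ring embedding $\iota:R\to L$.
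\end{enumerate}
Moreover, the natural map $Comm(E_R)\to QI(E_R)$ from the abstract commensurator to the quasi-isometry group is an isomorphism.}

\medskip
The dichotomy is false for $R=\Z[\frac1p]$. Indeed, $PSL_2(\Z[\frac1p])$ coarsely embeds in any irreducible cocompact lattice of $PSL_2(\R)\times PSL_2(\Q_p)$. Such a lattice is a subgroup of $PSL_2(\R)$ whose solvable subgroups are virtually abelian, which excludes both alternatives.

The next theorem recovers the ring from the large scale geometry.

\medskip\noindent
{\bf Theorem B (Classification).}
{\it Let $R$ and $R'$ be finitely generated domains generated by their units, with $R$ admissible. Then $E_R$ and $E_{R'}$ are quasi-isometric if and only if they have isomorphic finite index subgroups. In that case $R$ and $R'$ have isomorphic normalizations. In particular, if both rings are normal, the groups are quasi-isometric if and only if $R\cong R'$.}

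\medskip\noindent
{\bf Theorem C (Quasi-isometric rigidity).}
{\it Let $R$ be a finitely generated admissible domain, and let $\Delta$ be a finitely generated group quasi-isometric to $E_R$. Then $\Delta$ has a finite normal subgroup $N$ such that $\Delta/N$ and $E_R$ have isomorphic finite index subgroups.}

\medskip
The main argument does not need $R$ to be finitely generated, or even countable. For fields it gives a coarse analogue, in the case of $PGL_2$, of the Borel--Tits theorem on abstract homomorphisms \cite{BT}.

\medskip\noindent
{\bf Theorem D (Fields).}
{\it Let $K$ be a field containing $\Q(t)$ or $\Fp(s,t)$, and let $L$ be algebraically closed. A coarse embedding $PGL_2(K)\to PGL_2(L)$ either has image in finitely many right cosets of a Borel subgroup, or is close to a conjugate of the homomorphism induced by a field embedding $K\to L$. If $PGL_2(K)$ is coarsely equivalent to $PGL_2(K')$ for a field $K'$, then $K\cong K'$.}

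\medskip
We do not decide whether the Borel alternative actually occurs. We also make no claim about $PSL_2(R)$ when $E_R$ has infinite index in it.

\subsection{An outline of the proof of Theorem A}

The overall plan is that of Schwartz \cite{S1,S2} and Taback \cite{T}: first show that cusps go to cusps, and then use parallelograms to show that the map on cusps is algebraic. We keep their names for these stages. Their coarse separation arguments are not available here, and we replace them by counting.

\medskip\noindent
{\bf Step 1 (The geometry of the target).}
Any finitely generated subgroup of $PGL_2(L)$ can be colored with polynomially many colors in $\ell$, so that each monochromatic $\ell$-connected set lies in exponentially many cosets of unipotent groups.

\medskip\noindent
{\bf Step 2 (The Boundary Detection Theorem).}
Since $R$ is admissible, each cusp group contains cubes with $n^n$ points in which changing one coordinate has word length $O(n)$. The number $n^n$ exceeds all the exponential losses in Step 1. It follows that nearly all of a cube is sent into a few cosets of one unipotent group. Comparing overlapping cubes gives a map $\phi$ from the cusps to $\Pone(L)$.

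\medskip\noindent
{\bf Step 3 (The Parallelogram Lemma).}
If $\phi$ is not constant, bounds for unit equations show that it preserves most parallelograms whose sides are units.

\medskip\noindent
{\bf Step 4 (Action Rigidity).}
Parallelograms at a single cusp do not suffice, because the units of a ring such as $\Z[t^{\pm1}]$ satisfy too few additive relations. We compare the parallelograms at the three vertices of an ideal triangle. This produces a multiplicative identity, which removes all exceptions and makes $\phi$ additive. The homomorphism is then read off from $\phi$.

\section{Preliminary material}

\subsection{Coarse embeddings}\label{sec:coarse}

{\bf Definition.} A map of groups $f:G\to H$ is a \emph{coarse embedding} if
\begin{enumerate}
\item[(C1)] for each $\gamma\in G$, the set $\{f(g)^{-1}f(g\gamma):g\in G\}$ is finite;
\item[(C2)] for each finite $\Phi\subset H$, the set $\{g^{-1}g':f(g)^{-1}f(g')\in\Phi\}$ is finite.
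\end{enumerate}
It is a \emph{coarse equivalence} if also $H=f(G)\Phi$ for a finite set $\Phi$. Two maps $f,f'$ are \emph{close} if $\{f(g)^{-1}f'(g):g\in G\}$ is finite.

\medskip
For finitely generated groups these are the usual metric notions, and the coarse equivalences are the quasi-isometries. By (C2), the fibers of a coarse embedding have bounded cardinality.

If subgroups $G_1,G_2$ of a group satisfy $G_1\subset G_2\Phi$ with $\Phi$ finite, then $G_1\cap G_2$ has finite index in $G_1$. We call $G_1$ and $G_2$ \emph{commensurable} if their intersection has finite index in both. A subset of a metric space is \emph{$\ell$-connected} if any two of its points are joined by a chain in the subset with steps of length at most $\ell$.

\subsection{The groups $E_R$ and $\Gamma_R$}\label{sec:groups}

Let $R$ be an infinite domain with fraction field $K$, generated by its unit group $A$. Then every element of $R$ is a sum of units. Define M\"obius maps by
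$$\tau_x(z)=z+x,\qquad h_u(z)=uz,\qquad w(z)=-1/z.$$
The group $E_R$ is generated by $w$ and the $\tau_x$ with $x\in R$. Let $\Gamma_R\subset PGL_2(K)$ be generated by $E_R$ and the $h_u$ with $u\in A$. Each $h_u$ normalizes $E_R$, and $h_{u^2}\in E_R$. The stabilizer of $\infty$ in $\Gamma_R$ consists of the maps $\tau_xh_u$.

If $R$ is finitely generated then so is $A$ (see the proof of Lemma \ref{lem:mult}). In that case $\Gamma_R$ is finitely generated and $E_R$ has finite index in it. If $R=K$ then $\Gamma_R=PGL_2(K)$.

A finite index subgroup of $E_R$ contains, for each of the points $0,1,\infty$, a nontrivial unipotent fixing that point. Hence it lies in no Borel subgroup and has trivial centralizer.

\subsection{Valuations and units}\label{sec:val}

Throughout, $L$ is an algebraically closed field, so that $PGL_2(L)=PSL_2(L)$.

Let $S$ be a finitely generated domain with fraction field $F$, and let $F_0$ be the algebraic closure of the prime field in $F$. This is a number field or a finite field. As in Alperin and Shalen \cite{AS}, we use a finite set $V$ of discrete valuations of $F$ such that
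\begin{equation}\label{eq:V}
\text{if $x\in S$ and $v(x)\ge0$ for all $v\in V$, then $x$ is integral over $\Z$.}
\end{equation}
To obtain $V$, normalize a projective closure of $\operatorname{Spec}S$ over $\Z$, and take the prime divisors outside the preimage of $\operatorname{Spec}S$. An element $x$ as in \eqref{eq:V} is a global function on this projective scheme, and so is integral.

In characteristic zero we also choose an extension $\sigma:F\to\Cp$ of each embedding $F_0\to\Cp$, and call the resulting finite set $\Sigma$. In positive characteristic $\Sigma$ is empty.

\begin{lemma}\label{lem:mult}
Let $\Lambda\subset PGL_2(L)$ be finitely generated. There is a finitely generated group $G\subset L^\times$ with the following property. If $z\mapsto\alpha z+\beta$ is an element of $\Lambda$ of word length at most $n$, where $n\ge1$, then $\alpha$ is an element of $G$ of word length $O(n)$.
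\end{lemma}

\begin{proof}
Lift the generators to $SL_2(L)$ and let $S$ be the ring generated by their entries. Put $G=S^\times$ and consider the homomorphism
$$d\mapsto\big((v(d))_{v\in V},\ (\log|\sigma(d)|)_{\sigma\in\Sigma}\big).$$
Two units with the same valuations differ by an integer of $F_0$, by \eqref{eq:V}, and there are finitely many integers of $F_0$ with bounded conjugates. So bounded sets have finite preimages. Thus $G$ is finitely generated, and its word length is bounded by a linear function of the norm of the image.

An affine element of $\Lambda$ lifts to a triangular matrix with diagonal entries $d,d^{-1}\in S$, where $\alpha=d^2$. The entries of a word of length $n$ have valuations at least $-O(n)$ and absolute values at most $e^{O(n)}$. Applying this to $d$ and $d^{-1}$ proves the lemma.
\end{proof}

\begin{theorem}[Unit equations]\label{thm:unit}
Let $G\subset L^\times$ be finitely generated. Among elements of $G$ of word length at most $n$, the equations $x+y=1$ and $x+y+z=1$ have $O(\log^2 n)$ solutions in which no nonempty subsum of the left side vanishes.
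\end{theorem}

In characteristic zero the number of such solutions in all of $G$ is finite \cite{ESS}. In positive characteristic the solutions are described in \cite{V,DM}; the Appendix gives a short proof of the bound we need.

\section{The geometry of subgroups of $PGL_2(L)$}

In this section $\Lambda\subset PGL_2(L)$ is a finitely generated group with a left invariant word metric. For $\xi\in\Pone(L)$, let $U_\xi$ be the group of unipotent elements of $PGL_2(L)$ fixing $\xi$. We call $U_\xi\lambda$ a \emph{unipotent coset of direction $\xi$}. Two distinct unipotent cosets share at most one element, since a nontrivial unipotent has only one fixed point.

\subsection{A coloring}

The following construction is a variant of the usual covers which bound the asymptotic dimension of trees and of hyperbolic space \cite{G}. We need to keep track of how many cosets of vertex stabilizers occur.

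\begin{proposition}\label{prop:color}
There is a positive integer $C$ such that, for every integer $\ell\ge2$, the group $\Lambda$ has a coloring by at most $\ell^C$ colors in which every monochromatic $\ell$-connected set lies in at most $C^\ell$ unipotent cosets.
\end{proposition}

\begin{proof}
We may replace $\Lambda$ by its preimage in $SL_2(L)$, since a section of the projection distorts distances by a bounded amount. Let $S$ be the ring generated by the entries of $\Lambda$, and take $F,V,\Sigma$ from \S\ref{sec:val}.

For $v\in V$, the group $\Lambda$ acts on the tree $T_v$ of $SL_2(F)$, and elements fixing a vertex have $v$-integral trace \cite[Chapter II]{Se}. For $\sigma\in\Sigma$, it acts on hyperbolic $3$-space. Choose a basepoint $o$ in each of these spaces, a vertex in the case of a tree, and an integer $c\ge1$ bounding its displacement by the generators. We define one coloring for each space.

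\medskip\noindent
\emph{Trees.} Fix an end $\omega$ of $T_v$ and an integer valued height function toward $\omega$. Let $\Theta$ be the union of the segments $[o,\gamma o]$ with $|\gamma|\le\ell$. It has $e^{O(\ell)}$ vertices, although $T_v$ need not be locally finite. Let $z(\lambda)$ be the last vertex of the ray $[\lambda o,\omega)$ which lies in $\lambda\Theta$. Color $\lambda$ by the height of $z(\lambda)$ modulo $c\ell+1$.

Suppose that $d(\lambda,\lambda')\le\ell$. The rays from $\lambda o$ and $\lambda'o$ to $\omega$ merge at a vertex $m$ of $[\lambda o,\lambda'o]\subset\lambda\Theta\cap\lambda'\Theta$. Both $z(\lambda)$ and $z(\lambda')$ therefore lie on $[m,\omega)$, within $c\ell$ of $m$. If the colors agree, these vertices coincide. So $z$ is constant on every monochromatic $\ell$-connected set.

\medskip\noindent
\emph{Hyperbolic space.} Put $D=2c\ell$ and use coordinates $(\zeta,y)\in\Cp\times\R_{>0}$. Cut the slab $iD\le\log y<(i+1)D$ into cells by a square grid of side $e^{(i+2)D}$ in the variable $\zeta$. Color each cell by the parities of $i$ and of its two grid coordinates. The cells have diameter at most $4D+2$, and two points of the same color at distance less than $D$ lie in the same cell. Give $\lambda$ the color of $\sigma(\lambda)o$. If $\lambda_0,\lambda$ lie in one monochromatic $\ell$-connected set, the entries of $\sigma(\lambda_0^{-1}\lambda)$ are then bounded by $e^{C_1\ell}$ for a constant $C_1$.

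\medskip
The product of these colorings has at most $(c\ell+1)^{|V|}8^{|\Sigma|}$ colors. Let $X$ be a monochromatic $\ell$-connected set, and fix $\lambda_0\in X$. Divide $X$ into $e^{O(\ell)}$ classes by recording the following data about $\lambda$:
\begin{itemize}
\item for each $v\in V$, the vertex $\lambda^{-1}z(\lambda)\in\Theta$;
\item for each $\sigma\in\Sigma$, the entries of $\sigma(\lambda_0^{-1}\lambda)$, up to sets of diameter $e^{-C_1\ell}/5$;
\item in positive characteristic, the reduction of $\lambda$ modulo a fixed maximal ideal $\mathfrak m$ of $S$. The field $S/\mathfrak m$ is finite.
\end{itemize}

Let $\lambda,\lambda'$ be in the same class and put $x=\tr(\lambda'\lambda^{-1})-2$. The element $\lambda'\lambda^{-1}$ fixes a vertex in each $T_v$, so $x$ is integral over $\Z$. In characteristic zero, $x=\tr(\lambda^{-1}\lambda')-2$ has all its conjugates of absolute value at most $4/5$, and so $x=0$. In positive characteristic $x$ is zero or a root of unity, and it lies in $\mathfrak m$. Again $x=0$.

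Fix $\lambda_1$ in the class. The matrices $a=\lambda\lambda_1^{-1}$, and all their quotients $a'a^{-1}$, have trace $2$. If some $a$ is nontrivial, conjugate it to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The equations $\tr(a')=\tr(a'a^{-1})=2$ force every $a'$ to be upper triangular and unipotent. Hence each class lies in a unipotent coset.
\end{proof}

\subsection{Cubes in $\Lambda$}

Let $H_n=(\Z/n\Z)^n$ with the Hamming metric, in which the distance between two points is the number of coordinates where they differ.

\begin{lemma}\label{lem:hamming}
Let $k\ge1$ be an integer and put $b=10(k+1)$. For large $n$, every subset of $H_n$ with at least $n^{n-k}$ points contains a $b$-connected set with at least $n^{0.8n}$ points.
\end{lemma}

\begin{proof}
Choose $m=\lfloor n/b\rfloor$ disjoint blocks of $b$ coordinates. A \emph{line} is obtained by fixing all the coordinates outside one block, so there are $mn^{n-b}$ lines. Put $q=n^{b-k-1}=n^{0.9b}$. Whenever a line meets our set in a nonempty set of fewer than $q$ points, delete those points. Each line is used at most once, so fewer than $mn^{n-k-1}<n^{n-k}$ points are deleted.

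Take a $b$-connected component of what remains. It meets each line in no points or in at least $q$ points. Its projection to the first block therefore has at least $q$ points, and each fiber has the same property with respect to the other blocks. By induction the component has at least $q^m\ge n^{0.9(n-b)}$ points.
\end{proof}

\begin{proposition}\label{prop:cube}
For each integer $M\ge1$, the following holds for all sufficiently large $n$, depending only on $\Lambda$ and $M$. Let $\psi:H_n\to\Lambda$ be $Mn$-Lipschitz and at most $M$-to-one. Then there is $\xi\in\Pone(L)$ such that $\psi$ sends all but at most $n^{n-3}$ points into at most $n^{n/4}$ unipotent cosets of direction $\xi$.
\end{proposition}

\begin{proof}
Put $N=n^n$, and note that $e^{O(n)}=N^{o(1)}$. A \emph{plaque} is the preimage of a unipotent coset. Call it \emph{medium} if it has at least $N^{0.6}$ points, and \emph{large} if it has at least $N^{0.77}$ points. Large plaques are in particular medium.

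Distinct plaques share at most $M$ points, and a medium plaque has a well defined direction. Any $j$ plaques of size at least $N^a$ cover at least $jN^a-Mj^2/2$ points. For fixed $a>1/2$ and $j=\lceil2N^{1-a}\rceil$ this exceeds $N$. So there are at most $2N^{0.4}$ medium plaques and at most $2N^{0.23}$ large ones, and at most $2MN^{0.8}$ points lie on two medium plaques.

We claim that fewer than $n^{n-6}$ points lie on no large plaque. Suppose otherwise. Take $C$ from Proposition \ref{prop:color}, and put $k=C+7$, $b=10(k+1)$ and $\ell=bMn$. The coloring at scale $\ell$ has at most $n^{C+1}$ colors, so $n^{n-k}$ of these points have images of the same color. Lemma \ref{lem:hamming} gives a $b$-connected subset of them with at least $N^{0.8}$ points. Its image is $\ell$-connected, so the subset is covered by $C^\ell=N^{o(1)}$ plaques. One of these is large, a contradiction.

If a point lies on exactly one medium plaque, label it by the direction of that plaque. Let $e\in H_n$ have one nonzero coordinate. Divide each large plaque into parts according to the value of $\psi(y)^{-1}\psi(y+e)$, for which there are $N^{o(1)}$ possibilities. If $Y$ is a part of a plaque of direction $\xi$, then $Y+e$ also lies in a plaque of direction $\xi$. The parts with fewer than $N^{0.6}$ points contain at most $N^{0.83+o(1)}$ points altogether. Hence $y$ and $y+e$ are labelled, and have the same label, for all but $2n^{n-6}$ values of $y$.

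Every $e\in H_n$ is a sum of at most $n$ such elements, so the same statement holds for every $e$ with $2n^{n-5}$ exceptions. Averaging over $e$, we find a label $\xi$ carried by all but $2n^{n-5}$ points. Thus all but $3n^{n-5}$ points lie on large plaques of direction $\xi$. There are at most $2N^{0.23}\le N^{1/4}$ such plaques.
\end{proof}

\section{The Boundary Detection Theorem}\label{sec:BDT}

In this section and the next, $R$ is any admissible domain, $A=R^\times$, $\Gamma=\Gamma_R$, and $f:\Gamma\to PGL_2(L)$ is a coarse embedding. The \emph{cusps} are the points of $\mathcal C=\Gamma\cdot\infty\subset\Pone(K)$. They include all the elements of $R$.

\begin{theorem}[Boundary Detection]\label{thm:BDT}
There is a map $\phi:\mathcal C\to\Pone(L)$ such that, for each $x\in\mathcal C$, the set $\{f(g)^{-1}\phi(gx):g\in\Gamma\}$ is finite.
\end{theorem}

In particular, the image under $f$ of each left coset of the stabilizer of $\infty$ stays uniformly near a left coset of a Borel subgroup.

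\subsection{Boxes}

Since the units generate $K$, we can choose a transcendental unit $t$ in characteristic zero, and algebraically independent units $s,t$ in characteristic $p$. In the first case put $P=\Z$ and $c_j=j$. In the second put $P=\Fp[s]$ and $c_j=\sum j_is^i$, where $j=\sum j_ip^i$ is the expansion in base $p$. In both cases the elements $c_0=0,c_1,c_2,\dots$ of $P$ are distinct.

Fix $a\in A$, and let $\Gamma_0$ be generated by $\tau_1$, $h_t$, $h_a$ and, in characteristic $p$, also $h_s$. Suppose that
$$x_1,\dots,x_n\in\{t^j,\ at^j:0\le j<n\}$$
are linearly independent over $P$. The \emph{box} spanned by these elements is
$$W=\{c_{j_1}x_1+\dots+c_{j_n}x_n:0\le j_i<n\}.$$
We identify $W$ with $H_n$, and write $\tau(W)=\{\tau_y:y\in W\}$. If $y,y'\in W$ differ in one coordinate, then $\tau_{y-y'}$ has word length $O(n)$ in $\Gamma_0$.

By (C1), the elements $f(g)^{-1}f(g\gamma)$, with $g\in\Gamma$ and $\gamma$ a generator of $\Gamma_0$, form a finite set. Let $\Lambda$ be the group it generates. The maps
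\begin{equation}\label{eq:psi}
\psi:W\to\Lambda,\qquad \psi(y)=f(g)^{-1}f(g\tau_y)
\end{equation}
satisfy the hypotheses of Proposition \ref{prop:cube}, with $M$ independent of $g$, $n$ and $W$. So for $n$ beyond a bound independent of $g$ and $W$, there is a point $\xi$ such that
\begin{equation}\label{eq:box}
\text{$f$ sends all but $n^{n-3}$ points of $g\tau(W)$ into $n^{n/4}$ cosets of $U_\xi$.}
\end{equation}

We say that a finite set $X\subset\Gamma$ \emph{points to $\xi$ at scale $n$} if $f$ sends all but $n^{n-3}$ of its elements into $n^{n/3}$ cosets of $U_\xi$. The larger exponent allows for right translation. If \eqref{eq:box} holds, then by (C1) the set $g\tau(W)\gamma$ points to $\xi$, provided that $n$ is large in terms of $\gamma\in\Gamma$.

\begin{lemma}\label{lem:overlap}
Suppose that $X$ points to $\xi$ at scale $n$, that $X'$ points to $\xi'$ at scale $n$ or $n+1$, and that $|X\cap X'|\ge n^{n-1}$. If $n$ is large in terms of a bound $M$ for the fibers of $f$, then $\xi=\xi'$.
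\end{lemma}

\begin{proof}
Cosets of different directions share at most one element. If $\xi\ne\xi'$, then
$$|X\cap X'|\le n^{n-3}+(n+1)^{n-2}+M(n+1)^{2(n+1)/3}<n^{n-1}.\qedhere$$
\end{proof}

\subsection{Proof of the Boundary Detection Theorem}

Let $W_n$ be the box spanned by $1,t,\dots,t^{n-1}$. Then $W_n\subset W_{n+1}$. By \eqref{eq:box} and Lemma \ref{lem:overlap}, there is an integer $n_0$ such that, for each $g$, all the sets $g\tau(W_n)$ with $n\ge n_0$ point to one and the same point $\xi(g)$, and to no other.

We show that $\xi(g)$ depends only on $g\infty$. For $x\in R$ we have $g\tau_x\tau(W_n)=g\tau(W_n)\tau_x$, so $\xi(g\tau_x)=\xi(g)$.

Now let $a\in A$. By the exchange lemma of linear algebra, we can pass from $\{t^j\}_{j<n}$ to $\{at^j\}_{j<n}$ through independent subsets of their union, replacing one element at a time. Consecutive boxes share at least $n^{n-1}$ points. Hence, for large $n$, statement \eqref{eq:box} holds for $W=aW_n$ with $\xi=\xi(g)$. Since $gh_a\tau(W_n)=g\tau(aW_n)h_a$, we obtain $\xi(gh_a)=\xi(g)$. We may therefore define $\phi(g\infty)=\xi(g)$.

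Consider the map $\psi$ of \eqref{eq:psi} on the single box $W_{n_0}$. As $g$ varies there are only finitely many possibilities for $\psi$. If $n_0$ was taken large enough, two distinct values of $\psi$ lie in the same unipotent coset of direction $f(g)^{-1}\xi(g)$, and these two values determine that direction. Thus $f(g)^{-1}\phi(g\infty)$ takes finitely many values. For a general cusp $x=\gamma\infty$, write
$$f(g)^{-1}\phi(gx)=\big(f(g)^{-1}f(g\gamma)\big)\,f(g\gamma)^{-1}\phi(g\gamma\infty)$$
and apply (C1). \qed

\section{Action Rigidity}

\subsection{Triangles}

Identify $g\in\Gamma$ with the ordered triangle $(g0,g1,g\infty)$ of cusps. Right multiplication by
$$r=\tau_1w:z\mapsto1-1/z\qquad\text{and}\qquad\eta:z\mapsto1/z$$
generates all reorderings of the vertices. Right multiplication by $h_u$ replaces the middle vertex by $gu$. The elements $r$, $\eta$ and $h_u$ generate $\Gamma$.

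Call $g$ \emph{proper} if $\phi(g0)\ne\phi(g\infty)$, and \emph{regular} if $\phi(g0),\phi(g1),\phi(g\infty)$ are distinct. For proper $g$, choose $\hat g\in PGL_2(L)$ with $\hat g0=\phi(g0)$ and $\hat g\infty=\phi(g\infty)$. If $g$ is regular, we also require $\hat g1=\phi(g1)$, which determines $\hat g$. Put
$$\phi_g=\hat g^{-1}\circ\phi\circ g.$$
This map fixes $0$ and $\infty$, and it fixes $1$ when $g$ is regular.

\begin{theorem}[Action Rigidity]\label{thm:AR}
Suppose that $\phi$ is not constant. Then every element of $\Gamma$ is regular. There is an additive map $\theta:R\to L$ with
$$\theta(1)=1,\qquad\theta(v^2x)=\theta(v)^2\theta(x)\qquad(v\in A,\ x\in R),$$
such that for all $g\in E_R$, $x\in R$ and $v\in A$,
$$\widehat{g\tau_x}=\hat g\,\tau_{\theta(x)},\qquad\widehat{gw}=\hat g\,w,\qquad\widehat{gh_v}=\hat g\,h_{\theta(v)}.$$
\end{theorem}

By Theorem \ref{thm:BDT}, we can make our choices so that $f(g)^{-1}\hat g$ takes finitely many values. This has two consequences. The first comes from (C2), and the second from (C1) and Lemma \ref{lem:mult}.
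\begin{enumerate}
\item[(P1)] The set $\{g^{-1}g':g,g'\text{ proper},\ \hat g=\hat g'\}$ is finite.
\item[(P2)] Let $\Gamma_0\subset\Gamma$ be finitely generated. There is a finitely generated group $G\subset L^\times$ with the following property. If $\gamma\in\Gamma_0$, the elements $g,g\gamma$ are proper, and $\hat g^{-1}\widehat{g\gamma}$ has the form $z\mapsto\alpha z+\beta$, then $\alpha$ is an element of $G$ of length $O(|\gamma|+1)$.
\end{enumerate}
Note that if $g$ is proper, $\gamma=\tau_xh_u$ and $g\gamma$ is regular, then (P2) applies with $\alpha=\phi_g(x+u)-\phi_g(x)$.

\medskip\noindent
{\bf Definition.} A set $J\subset\Z$ is \emph{thin} if $|J\cap[-n,n]|=O(n^\epsilon)$ for every $\epsilon>0$. A statement holds for \emph{almost all} $u\in A$ if, for each $c\in A$, it holds at $u=ct^j$ for all $j$ outside a thin set.

\medskip
We may combine finitely many such statements, and discard finitely many values of $u$. A statement which holds for almost all $u$ still does so after the substitution of $cu$, $c/u$ or $cu^2$ for $u$, with $c\in A$ fixed.

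\begin{lemma}\label{lem:thin}
If $g$ is proper, then $gh_u$ is regular for almost all $u$.
\end{lemma}

\begin{proof}
Replacing $g$ by $gh_c$, it suffices to consider $u=t^j$. Let $\mathcal E$ be the set of $g'\in\Gamma$ with $\phi(g'0)=\phi(g0)$ and $\phi(g'\infty)=\phi(g\infty)$. We will show that too many exceptional $j$ would make $\mathcal E$ grow too fast.

Let $\Gamma_0=\langle\tau_1,h_t,w\rangle$. If $\gamma\in\Gamma_0$ and $g\gamma\in\mathcal E$, then $\hat g^{-1}\widehat{g\gamma}$ has the form $z\mapsto\alpha z$. By (P1) and (P2), there is an integer $d$ such that
\begin{equation}\label{eq:poly}
\#\{\gamma\in\Gamma_0:|\gamma|\le n,\ g\gamma\in\mathcal E\}=O(n^d).
\end{equation}

Put
$$e_j^+=\begin{pmatrix}1&t^j\\0&1\end{pmatrix},\qquad e_j^-=\begin{pmatrix}1&0\\t^{-j}&1\end{pmatrix}.$$
These send $(0,\infty)$ to $(t^j,\infty)$ and $(0,t^j)$ respectively. Call $j$ \emph{singular} for $g'\in\mathcal E$ if $g'h_{t^j}$ is not regular. This means that $g'e_j^\varepsilon\in\mathcal E$ for a sign $\varepsilon$, which we call the sign of $j$.

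Suppose that $i$ and $j$ are singular for $g'$ with the same sign $\varepsilon$. Since $e_j^\varepsilon(t^i)=e_i^\varepsilon(t^j)$, the triangles $g'e_j^\varepsilon h_{t^i}$ and $g'e_i^\varepsilon h_{t^j}$ have the same image under $\phi$. They differ by a triangular matrix whose eigenvalues have ratio $t^{i-j}$. If they are regular, then (P1) gives $|i-j|\le D$ for a constant $D$. So if $|i-j|>D$, then $i$ is singular for $g'e_j^\varepsilon$.

Now let $J\subset[-n,n]$ consist of $m$ indices which are singular for $g$ and pairwise more than $D$ apart. Fix $k\ge1$, and perform the following operation $k$ times, starting from $g'=g$. Keep at least half of $J$, all of one sign $\varepsilon$; choose one of these indices $j$ and remove it; and replace $g'$ by $g'e_j^\varepsilon$. The remaining indices are singular for the new $g'$. We obtain a product
$$\gamma=e_{j_1}^{\varepsilon_1}\cdots e_{j_k}^{\varepsilon_k}$$
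of length $O(kn)$ with $g\gamma\in\mathcal E$. We also require the subset sums of $\varepsilon_1j_1,\dots,\varepsilon_kj_k$ to be distinct, which forbids at most $3^k$ indices at each step. At least $m/2^k-2-3^k$ choices remain at every step.

Each entry of the product matrix is a sum of monomials whose exponents are distinct subset sums, so there is no cancellation. An entry has at most $2^k$ monomials, and each $t^{\varepsilon_ij_i}$ occurs in an off-diagonal entry. Hence $\gamma$ determines the choices up to a number of possibilities depending only on $k$. By \eqref{eq:poly}, $m^k=O(n^d)$ with a constant depending on $k$. Since $k$ is arbitrary, the singular indices form a thin set.
\end{proof}

\subsection{The Parallelogram Lemma}

\begin{lemma}[Parallelogram Lemma]\label{lem:par}
If $g$ is regular, then for almost all $u$ we have $\phi_g(u)\ne0,\infty$ and
\begin{equation}\label{eq:par}
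\phi_g(1+u)=1+\phi_g(u).
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:thin} to $g$ and $g\tau_1$. For almost all $u$, the numbers
$$X=\phi_g(u),\qquad Y=\phi_g(1+u)-1$$
are finite and nonzero. Put $Z=\phi_g(1+u)-\phi_g(u)$, so that
$$X-Y+Z=1.$$
Fix $c\in A$ and consider $u=ct^j$ with $|j|\le n$. Apply (P2) with $\gamma$ equal to $h_u$, $\tau_1h_u$ and $\tau_u$. It shows that $X$, $-Y$ and, if it is nonzero, $Z$ have length $O(n)$ in a fixed finitely generated subgroup of $L^\times$. By (P1), each value of $X$, and each value of $Y$, occurs for boundedly many $u$.

By Theorem \ref{thm:unit}, after discarding $O(\log^2n)$ values of $j$ we have $Z\ne0$, and two of the terms $X,-Y,Z$ cancel. If $Z=Y$ then $X=1$, and if $Z=-X$ then $Y=-1$. These cases occur for boundedly many $j$. In the remaining case $X=Y$, which is \eqref{eq:par}.
\end{proof}

We now compare the three vertices of a regular triangle $g$. We have $\phi_{gr}=r^{-1}\phi_gr$ and $rw=\tau_1$, so
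\begin{equation}\label{eq:rot}
\phi_{gr}(wu)=r^{-1}\big(\phi_g(1+u)\big).
\end{equation}
Thus \eqref{eq:par} is equivalent to $\phi_{gr}(wu)=w\phi_g(u)$. Apply this successively to the pairs $(g,u)$, $(gr,wu)$ and $(gr^2,u)$. Since $r^3=w^2=1$, we obtain $\phi_g(wu)=w\phi_g(u)$, that is,
\begin{equation}\label{eq:inv}
\phi_g(u)\,\phi_g(-1/u)=-1
\end{equation}
for almost all $u$.

Suppose that $gh_v$ is also regular. Then $\phi_{gh_v}(z)=\phi_g(vz)/\phi_g(v)$. Identity \eqref{eq:inv} for $gh_v$ at $vu$ reads $\phi_g(v^2u)\phi_g(-1/u)=-\phi_g(v)^2$. Dividing by \eqref{eq:inv} for $g$ at $u$ gives
\begin{equation}\label{eq:sq}
\phi_g(v^2u)=\phi_g(v)^2\,\phi_g(u)
\end{equation}
for almost all $u$. The passage from addition and inversion to a multiplicative identity is in the spirit of Hua's theorem \cite{H}.

\subsection{Every triangle is regular}

Assume from now on that $\phi$ is not constant. Some element is proper, since otherwise $g\mapsto\phi(g\infty)$ would be invariant under right multiplication by $w$, and hence by $\Gamma$. By Lemma \ref{lem:thin}, some element is regular. Let $\mathcal R$ be the set of elements which can be reached from it by right multiplications by $r$, $\eta$ and the $h_v$, passing only through regular elements.

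\begin{lemma}\label{lem:chi}
There is a homomorphism $\chi:A\to L^\times$, with finite kernel and $\chi(-1)=1$, such that $\phi_g(v)^2=\chi(v)$ whenever $g\in\mathcal R$ and $gh_v$ is regular.
\end{lemma}

\begin{proof}
Fix $g\in\mathcal R$. Consider those $v$ for which $\phi_g(v^2u)/\phi_g(u)$ equals a constant $\chi_g(v)\in L^\times$ for almost all $u$. They form a subgroup of $A$, on which $\chi_g$ is a homomorphism. By \eqref{eq:sq} and Lemma \ref{lem:thin} this subgroup contains almost all $v$, so it equals $A$. Clearly $\chi_g(-1)=1$, and $\chi_g(v)=\phi_g(v)^2$ whenever $gh_v$ is regular.

The definition gives $\chi_{gh_v}=\chi_g$ when $gh_v$ is regular. Squaring the identities
$$\phi_{g\eta}(1/u)=1/\phi_g(u),\qquad\phi_{gr}(-1/u)=-1/\phi_g(u)$$
shows that $\chi_{g\eta}$ and $\chi_{gr}$ agree with $\chi_g$ at almost all $u$, and hence everywhere. So $\chi=\chi_g$ does not depend on $g\in\mathcal R$.

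If $\chi(v)=1$, then for some $u$ the triangles $gh_u$ and $gh_{v^2u}$ are regular and have the same image. By (P1) there are finitely many such $v$.
\end{proof}

We will use the lemma in the following form. Let $g\in\mathcal R$, and let $x_0=0$, $x_1=1$, $x_2,\dots,x_k$ be elements of $R$ whose consecutive differences are units. Suppose that the values $\phi_g(x_i)$ are finite and that consecutive values are distinct. Then
\begin{equation}\label{eq:path}
\big(\phi_g(x_{i+1})-\phi_g(x_i)\big)^2=\chi(x_{i+1}-x_i)\qquad(0\le i<k).
\end{equation}
This is clear for $i=0$. For the inductive step, apply Lemma \ref{lem:chi} to the triangle $g(x_i,x_{i-1},\infty)\in\mathcal R$, with $v=(x_{i+1}-x_i)/(x_{i-1}-x_i)$.

\begin{lemma}\label{lem:regular}
We have $\mathcal R=\Gamma$.
\end{lemma}

\begin{proof}
We first find a finite set $A_0\subset A$ such that
\begin{equation}\label{eq:escape}
g\in\mathcal R,\quad u\notin A_0,\quad\phi_g(u)=0\quad\Longrightarrow\quad\phi_g(1+u)=\infty.
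\end{equation}
Suppose that $\phi_g(u)=0$ and that $y=\phi_g(1+u)$ is finite.

If $y=1$, then $g$ and $g\tau_u$ are regular triangles with the same image, and (P1) confines $u$ to a finite set. If $y\ne1$, then \eqref{eq:path} for the path $0,1,1+u$ gives $(y-1)^2=\chi(u)$. So $y=0$ implies $\chi(u)=1$. If $y\ne0,1$, we can extend the path to $u$, and \eqref{eq:path} gives $y^2=1$. Then $y=-1$ and $\chi(u)=4$. Since $\chi$ has finite kernel, this proves \eqref{eq:escape}. Enlarge $A_0$ so that it is invariant under $w$.

By \eqref{eq:rot}, the conclusion of \eqref{eq:escape} says that $\phi_{gr}(wu)=0$. Using this three times, we see that
$$g\in\mathcal R,\quad u\notin A_0,\quad\phi_g(u)=0\quad\Longrightarrow\quad\phi_g(-1/u)=0.$$

Now suppose that $\phi_g(a)=0$ for some $g\in\mathcal R$ and $a\in A$. For almost all $v$ we have $gh_v\in\mathcal R$, $a/v\notin A_0$ and $\phi_{gh_v}(a/v)=0$. It follows that $\phi_{gh_v}(-v/a)=0$, and so $\phi_g(-v^2/a)=0$ for almost all $v$. This contradicts Lemma \ref{lem:thin}.

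Replacing $g$ by $g\eta$ excludes $\phi_g(a)=\infty$ as well. Hence $gh_a$ is regular for all $g\in\mathcal R$ and $a\in A$. So $\mathcal R$ is invariant under a generating set of $\Gamma$.
\end{proof}

\subsection{Proof of the Action Rigidity Theorem}

We show that \eqref{eq:par} holds without exceptions. Let $g\in\Gamma$ and $u\in A$, and define $X,Y,Z$ as in Lemma \ref{lem:par}. By Lemma \ref{lem:regular} and \eqref{eq:path},
$$X^2=Y^2=\chi(u),\qquad Z^2=1,\qquad X-Y=1-Z.$$
If $X\ne Y$, then the characteristic of $L$ is not $2$, and $Y=-X$, $Z=-1$ and $X=1$. So \eqref{eq:par} holds whenever $\chi(u)\ne1$.

The derivations above now give \eqref{eq:inv} whenever $\chi(u)\ne1$, and \eqref{eq:sq} whenever $\chi(u)\ne1$ and $\chi(uv)\ne1$. Given arbitrary $u$ and $v$, choose $a$ with $\chi(u/a)\ne1$ and $\chi(uv/a)\ne1$. Applying \eqref{eq:sq} to $gh_a$ at $u/a$ yields
\begin{equation}\label{eq:exact}
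\phi_g(v^2u)=\chi(v)\phi_g(u)\qquad\text{for all }g,u,v.
\end{equation}
If $\chi(u)\ne1$, then \eqref{eq:exact} and \eqref{eq:inv} give $\phi_g(-u)=\chi(u)\phi_g(-1/u)=-\phi_g(u)$. Passing to $gh_a$ again removes the restriction:
\begin{equation}\label{eq:odd}
\phi_g(-u)=-\phi_g(u)\qquad\text{for all }g,u.
\end{equation}

Suppose that $\chi(v)=1$. By \eqref{eq:exact}, $\phi(g(v^2))=\phi(g1)$ for every $g$. Taking $g=\tau_{x-u}h_u$ gives $\phi(x+(v^2-1)u)=\phi(x)$ for all $x\in R$ and $u\in A$. So all the triangles $\tau_{(v^2-1)u}$ have the same image. Since $A$ is infinite, (P1) forces $v=\pm1$.

It remains to check \eqref{eq:par} for $u=\pm1$. For $u=-1$ it follows from $\phi_g(-1)=-1$. For $u=1$, identity \eqref{eq:odd} for $g\tau_1$ gives $\phi_g(2)-\phi_g(1)=\phi_g(1)-\phi_g(0)=1$. Thus \eqref{eq:par}, and with it \eqref{eq:inv}, holds for all $g$ and $u$.

Apply \eqref{eq:par} to $g\tau_xh_v$ at $u/v$. This gives
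$$\phi_g(x+v+u)-\phi_g(x+v)=\phi_g(x+u)-\phi_g(x)$$
for all $x\in R$ and $u,v\in A$. Every element of $R$ is a sum of units, so $\theta_g=\phi_g|_R$ is additive. Hence $\widehat{g\tau_x}=\hat g\tau_{\theta_g(x)}$ and $\theta_{g\tau_x}=\theta_g$.

Since $\phi_g(-1)=-1$, we have $\widehat{gw}=\hat gw$ and $\phi_{gw}=w\phi_gw$. By \eqref{eq:inv}, the additive maps $\theta_{gw}$ and $\theta_g$ agree on units, so they are equal. Therefore $\theta=\theta_g$ is independent of $g\in E_R$. The formula $\widehat{gh_v}=\hat gh_{\theta(v)}$ holds by definition, and $\theta(v^2x)=\theta(v)^2\theta(x)$ follows from \eqref{eq:exact} and additivity. \qed

\section{Theorems A, B, C and D}

\subsection{Proof of Theorem A}\label{sec:pfA}

First let $R$ be any admissible domain and $f:\Gamma_R\to PGL_2(L)$ a coarse embedding. Take $\phi$ from Theorem \ref{thm:BDT}. If $\phi$ has constant value $\xi$, then $f(g)^{-1}\xi$ takes finitely many values. The image of $f$ then lies in finitely many right cosets of the stabilizer of $\xi$.

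Otherwise let $\mu=\hat1$. By Theorem \ref{thm:AR}, the map $\rho_0(g)=\mu^{-1}\hat g$ is a homomorphism on $E_R$, with $\rho_0(\tau_x)=\tau_{\theta(x)}$ and $\rho_0(w)=w$. The restriction of $f$ to $E_R$ is close to the homomorphism
$$\rho(g)=\mu\rho_0(g)\mu^{-1}=\hat g\mu^{-1}.$$
The kernel of $\rho$ is finite by (C2). It is therefore centralized by a finite index subgroup of $E_R$, and is trivial by \S\ref{sec:groups}. In particular $\theta$ is injective.

Let $R_0\subset R$ be the subring additively generated by the squares of units. Theorem \ref{thm:AR} shows that $\theta|_{R_0}$ is a ring embedding. Since $K$ is algebraic over the fraction field of $R_0$, it extends to a field embedding $\iota:K\to L$. For each unit $u$ we have $\theta(u)^2=\theta(u^2)=\iota(u)^2$, and so
\begin{equation}\label{eq:sign}
\theta(u)=\pm\iota(u).
\end{equation}
Taking additive spans gives $\theta(R)=\iota(R)$. Hence $\rho_0(E_R)=E_{\iota(R)}$.

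Now let $R$ be finitely generated. Then $E_R$ has finite index in $\Gamma_R$, so we can fix a coarse equivalence $\Gamma_R\to E_R$ which is the identity on $E_R$. Composing with it extends any coarse embedding of $E_R$ to $\Gamma_R$. This proves the dichotomy.

Finally, let $f$ be a quasi-isometry of $E_R$, and let $L$ be an algebraic closure of $K$. The first alternative would put a finite index subgroup of $E_R$ in a Borel subgroup, which is impossible. So $f$ is close to $\rho$. Since $f$ is coarsely onto, each of $\rho(E_R)$ and $E_R$ lies in finitely many right cosets of the other. Thus $\rho$ restricts to an isomorphism between finite index subgroups of $E_R$, and $Comm(E_R)\to QI(E_R)$ is surjective.

For injectivity, let $\alpha,\beta$ be close homomorphisms. The nonempty level sets of $g\mapsto\alpha(g)^{-1}\beta(g)$ are the right cosets of the subgroup where $\alpha=\beta$. There are finitely many of them, so $\alpha$ and $\beta$ agree on a subgroup of finite index. \qed

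\subsection{Proof of Theorem B}

Groups with isomorphic finite index subgroups are quasi-isometric. Conversely, let $f:E_R\to E_{R'}$ be a quasi-isometry. Then $R'$ is infinite. Let $K'$ be its fraction field and $L$ an algebraic closure of $K'$. As above, $f$ is close to an injective homomorphism whose image is commensurable with $E_{R'}$. This proves the first assertion. Identifying $R$ with $\iota(R)$, we find that $\mu E_R\mu^{-1}$ and $E_{R'}$ are commensurable.

Traces in $PSL_2(L)$ are defined up to sign and are invariant under conjugation. There is a finite index additive subgroup $I\subset R$ such that $\mu$ conjugates the elementary matrices with off-diagonal entry in $I$ into $E_{R'}$. The trace of a product of an upper and a lower one shows that $xy\in R'$ for $x,y\in I$. Given $z\in R$, choose $x\ne0$ with $x,zx\in I$. Then $z=(zx\cdot x)/x^2\in K'$.

If $u\in R^\times$, some power of $\operatorname{diag}(u,u^{-1})$ is conjugate into $E_{R'}$. So $u^m+u^{-m}\in R'$ for some $m\ge1$, and $u$ is integral over $R'$. Hence $R$ lies in the normalization of $R'$. By symmetry $R'$ lies in the normalization of $R$, and the two normalizations coincide. \qed

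\subsection{Proof of Theorem C}

We use the standard quasi-action argument, as in \cite{S2,T}. It requires the following uniformity: the quasi-isometries $f$ of $E_R$ with given constants and with $f(1)=1$ represent only finitely many elements of $QI(E_R)$.

To see this, extend $f$ to $\Gamma_R$ as in \S\ref{sec:pfA}. In the construction of $\xi(g)$ in \S\ref{sec:BDT} we may take $\Lambda=E_R$, with $M$ depending only on the given constants. Then $n_0$, and a finite set containing all the points $f(g)^{-1}\phi(g\infty)$, can be chosen independently of $f$. For each $g$ there are finitely many possibilities for $f(g)$, and hence for $\phi(g\infty)$. So there are finitely many possibilities for $\rho(g)=\hat g\,\hat1^{-1}$. As $E_R$ is finitely generated, there are finitely many possibilities for $\rho$.

Let $q:\Delta\to E_R$ be a quasi-isometry with coarse inverse $\bar q$. The maps $f_\delta(g)=q(\delta\,\bar q(g))$ are quasi-isometries with uniform constants, and their classes define a homomorphism $\pi:\Delta\to QI(E_R)$. Left translations embed $E_R$ in $QI(E_R)$, because finite index subgroups of $E_R$ have trivial centralizer. By the previous paragraph there is a finite set $\Phi\subset QI(E_R)$ with
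$$\pi(\delta)\in f_\delta(1)\,\Phi\qquad\text{for all }\delta\in\Delta.$$
The map $\delta\mapsto f_\delta(1)$ is a quasi-isometry from $\Delta$ to $E_R$. It has finite fibers, so $N=\ker\pi$ is finite. It is coarsely onto, so $E_R\subset\pi(\Delta)\Phi'$ for a finite set $\Phi'$. Since also $\pi(\Delta)\subset E_R\Phi$, the groups $\pi(\Delta)$ and $E_R$ are commensurable. \qed

\subsection{Proof of Theorem D}

Apply \S\ref{sec:pfA} with $R=K$, and suppose that $\phi$ is not constant. In characteristic $2$, equation \eqref{eq:sign} gives $\theta=\iota$. In any other characteristic every element of $K$ is a difference of two squares, so $R_0=K$ and again $\theta=\iota$. Theorem \ref{thm:AR} now gives $\hat g=\mu\,\iota(g)$ for all $g\in PGL_2(K)$, which proves the first assertion.

Suppose that $f$ is a coarse equivalence onto $PGL_2(K')$, and let $L$ be an algebraic closure of $K'$. Then $K'$ is infinite, the Borel alternative is excluded as before, and $\mu PGL_2(\iota K)\mu^{-1}$ is commensurable with $PGL_2(K')$. The group $\mu PSL_2(\iota K)\mu^{-1}$ is infinite and simple. It therefore lies in $PGL_2(K')$, and hence in its commutator subgroup $PSL_2(K')$. Taking traces gives $\iota K\subset K'$. The reverse inclusion follows by symmetry. \qed

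\section*{Appendix}

We prove Theorem \ref{thm:unit} in characteristic $p$, by the usual descent through Frobenius; compare \cite{V,DM}.

Let $S$ be the normalization of the ring generated by $G$, and let $F$ be its fraction field. We may enlarge $G$ to the finitely generated group $S^\times$. Then $G\cap F^q=G^q$ for each power $q$ of $p$. The \emph{depth} of a tuple of elements of $F$ is the supremum of those $e$ for which all its entries lie in $F^{p^e}$. There is $e_0=O(\log n)$ such that every element of $G$ of length at most $2n$ and depth at least $e_0$ belongs to the finite torsion subgroup.

\medskip\noindent
\emph{Two terms.} We show that $ax+by=1$ has $O(\log n)$ solutions of length at most $n$, for any $a,b\in F^\times$. Assign to a solution the depth of $(ax,by)$. Solutions of depth at least $e_0$ differ by torsion, so their number is bounded.

Take two solutions $(x,y)$ and $(\alpha x,\beta y)$ of depth exactly $e$, and put $q=p^e$. Then $\alpha,\beta\in G^q$ and
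$$ax(\alpha-\beta)=1-\beta.$$
Suppose that $\alpha,\beta\in G^{pq}$. If $\alpha\ne\beta$, this equation would give depth greater than $e$. So $\alpha=\beta$, and then both equal $1$. Hence there are at most $[G:G^p]^2$ solutions of each finite depth.

\medskip\noindent
\emph{Three terms.} Consider solutions of $x+y+z=1$ with no vanishing subsum. Boundedly many of length at most $n$ have depth at least $e_0$. Each of the others is the $p^e$-th power, for some $e<e_0$, of a solution of depth zero and length $O(n)$. It suffices to show that there are $O(\log n)$ of the latter.

Fix a solution $(x_0,y_0,z_0)$ of depth zero. The solutions congruent to it modulo $G^p$ have the form $(\alpha x_0,\beta y_0,\gamma z_0)$, where
$$\alpha x_0+\beta y_0+\gamma z_0=1,\qquad\alpha,\beta,\gamma\in F^p.$$
The $F^p$-span of $x_0,y_0,z_0$ contains $F^p$ properly, so this linear system over $F^p$ has rank at least two. Since $G/G^p$ is finite, the solutions of depth zero therefore lie on finitely many affine lines in the plane $x+y+z=1$.

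On each line at least two coordinates are nonconstant. If two nonconstant coordinates are not proportional, they satisfy an equation $ax+by=1$ with $ab\ne0$, and the two term bound applies. Otherwise all the nonconstant coordinates are proportional. Their sum is constant, so it is zero, and every point of the line has a vanishing subsum. \qed

\end{document}
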